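\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fii}{\mathfrak{i}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\LBA}{\mathbf{LBA}}
\newcommand{\DY}{\on{DY}}
\newcommand{\Inn}{\on{Inn}}
\newcommand{\id}{\on{id}}
\newcommand{\tr}{\on{tr}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hh}{[[\hbar]]}
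\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\epf}{\hfill\qed\medskip}

\begin{document}

\title[Uniqueness of functorial quantization]{Uniqueness of functorial
quantization for finite dimensional Lie bialgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all quantization functors give isomorphic quantizations of a
finite dimensional Lie bialgebra. In particular, its Etingof--Kazhdan
quantization does not depend on the associator. The hypothesis on the
dimension cannot be dropped: any two associators are separated by a finitely
presented graded Lie bialgebra. As an application, we determine which duality
operations commute with a given quantization functor. All of them do in finite
dimension, while in the graded case this happens exactly for the functors of
even associators.
\end{abstract}

\maketitle

Throughout, $\kk$ is a field of characteristic $0$. Lie bialgebras are defined
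over $\kk$, and isomorphisms of quantized universal enveloping (QUE) algebras
are $\kk\hh$-linear.

\section*{Introduction}

Etingof and Kazhdan \cite{EK1,EK2} attached to each Drinfeld associator $\Phi$
a functor $Q_\Phi$ from Lie bialgebras to QUE algebras, given by universal
formulas. Taking the opposite product, the opposite coproduct and the dual
generates an action of the dihedral group $D_4=\langle op,cop,*\rangle$ on both
sides. Let $\epsilon:D_4\to\{\pm1\}$ be the character equal to $-1$ on these
three generators, and set $\bar\Phi(A,B)=\Phi(-A,-B)$. Enriquez and Geer
\cite{EG} proved, using \cite{EH} for $\theta=cop$, that
\begin{equation}\label{EGthm}
Q_\Phi(\fa^\theta)\simeq Q_\Phi(\fa)^\theta\ \text{ if }\epsilon(\theta)=1,
\qquad
Q_\Phi(\fa^\theta)\simeq Q_{\bar\Phi}(\fa)^\theta\ \text{ if }\epsilon(\theta)=-1 .
\end{equation}
They deduced that $Q_\Phi$ commutes with doubles. Compatibility with the second
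half of $D_4$ is thus a special case of a basic question: does $Q_\Phi(\fa)$
depend on $\Phi$?

The known general results concern functors. Tamarkin \cite{Ta} showed that, in
his construction, different associators give non-isomorphic functors. Merkulov
and Willwacher \cite{MW1,MW2} proved that the classes of universal quantizations
form a torsor under the Grothendieck--Teichm\"uller group, and so can be
identified with associators. Merkulov and \v Zivkovi\'c \cite{MZ} showed that
every class is compatible with a duality involution; a statement of this kind
had been indicated in \cite{EG}. These results do not decide the question for a
given $\fa$, since an isomorphism need not come from a universal formula.
Independence of $\Phi$ was known for special families, such as Kac--Moody
bialgebras \cite{EK6} and nondegenerate triangular Lie bialgebras (see
\cite{En}). We know of no earlier example of dependence.

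In this paper we prove the following statements.
\begin{itemize}
\item[(A)] {\em If $\fa$ is finite dimensional, then $Q(\fa)\simeq Q'(\fa)$ for
any two quantization functors $Q,Q'$} (Theorems \ref{thm:fd} and
\ref{thm:main}).
\item[(B)] {\em If $\Phi\neq\Phi'$, there is a finitely presented
$\mathbb N$-graded Lie bialgebra $\fa$ with finite dimensional components such
that $Q_\Phi(\fa)\not\simeq Q_{\Phi'}(\fa)$} (Theorem \ref{thm:sep}).
\item[(C)] {\em Each quantization functor is equivalent to $Q_\Phi$ for exactly
one $\Phi$} (Theorem \ref{thm:class}).
\end{itemize}
Statement (C) is a complement to \cite{MW2}: it says that the Etingof--Kazhdan
map itself is a bijection.

The proofs go as follows. For a finite dimensional double $\fd$, Drinfeld
\cite{Dr1,Dr2} showed that two associators differ by an invariant twist $F$.
This twist deforms the coalgebra $U(\fd)/U(\fd)\fg$ of each Lagrangian
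subalgebra $\fg$, and we prove that the deformation is always trivial.
Parabolic reduction leaves two cases. In one, $\fg$ is semisimple and
Whitehead's lemma applies. In the other, $\fd$ has a short filtration which
leaves no room for an obstruction. This gives (A) for the functors $Q_\Phi$.
For (B), we show that the twist of $\fsl_N$ moves some submodule $R$ of a
tensor product, and we use $R$ as the space of quadratic relations of a Lie
bialgebra. Statement (C) follows from a first order form of (B) and a dimension
count. This count is the only place where we use \cite{MW1} and graph
complexes.

In the last section we return to (\ref{EGthm}). In finite dimension, every
quantization functor commutes with all of $D_4$ and with doubles. For graded
Lie bialgebras, the index two subgroup found in \cite{EG} is optimal unless
$\Phi=\bar\Phi$.

\section{Background on quantization functors}

\subsection{Quantization functors}\label{sec:QF}

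We use the prop $\on{Bialg}$ of bialgebras, the completed prop $\LBA$ of Lie
bialgebras with generators $\mu,\delta$, the prop $S(\LBA)$, and the inner
automorphisms $\Inn(\Xi)$, as in \cite[\S1]{EG}. Statement numbers in \cite{EG}
refer to its arXiv version. A {\em quantization functor} is a prop morphism
$Q:\on{Bialg}\to S(\LBA)$ which gives the symmetric bialgebra at $\mu=\delta=0$,
and whose commutator and cocommutator are given to lowest order by $\mu$ and
$\delta$. It induces an isomorphism from the completion of $\on{Bialg}$ onto
$S(\LBA)$ \cite{EK2,EE}. The functors $Q$ and $\Inn(\Xi)\circ Q$, where
$\Xi=\id+$ higher terms, are called {\em equivalent}.

The {\em degree} of an operation is its degree in $\delta$. An automorphism
$\varphi$ of $\LBA$ or $S(\LBA)$ has {\em order $\geq n$} if $\varphi-\id$ raises
degrees by at least $n$. For $n\geq1$, the part which raises degrees by exactly
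$n$ is then a derivation, the {\em $n$th term} of $\varphi$. The next statement
is \cite[Prop.~3.3]{EG} applied to $Q'\circ Q^{-1}$; its second part is read off
from the formulas in the proof given there.

\begin{fact}\label{fact:EG}
Any two quantization functors are related by
$Q'=\Inn(\Xi)\circ S(\varphi)\circ Q$, where $\varphi\in\on{Aut}(\LBA)$ has order
$\geq1$. If $Q'\circ Q^{-1}$ has order $\geq n\geq1$, one can take $\Xi\equiv\id$
modulo degree $n$ and $\varphi$ of order $\geq n$, with $n$th term depending
linearly on the $n$th term of $Q'\circ Q^{-1}$.
\end{fact}

\subsection{Deformations}

Let $\fa_\hbar=(\fa\hh,\mu_\hbar,\delta_\hbar)$ be a formal deformation of a Lie
bialgebra $\fa$. We write $Q(\fa_\hbar)$ for the QUE algebra obtained by
evaluating $Q$ at $(\mu_\hbar,\hbar\delta_\hbar)$, and $Q(\fa)$ when the
deformation is constant. An automorphism $\varphi$ of order $\geq1$ defines a
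deformation $\fa^\varphi$: evaluate $\varphi(\mu)$ and $\hbar^{-1}\varphi(\delta)$
at $(\mu,\hbar\delta)$. In the situation of Fact \ref{fact:EG}, $\Xi$ gives an
isomorphism $Q'(\fa)\simeq Q(\fa^\varphi)$. Quantization is an equivalence of
categories \cite[Thm.~2.1]{EK2}, so
\begin{equation}\label{crit}
Q'(\fa)\simeq Q(\fa)\iff \fa^\varphi\text{ is trivial, i.e., isomorphic to }\fa\hh .
\end{equation}
A {\em coboundary} is the first order variation of $(\mu,\delta)$ under some
$y\in\on{End}(\fa)$.

\begin{lemma}\label{lem:def}
{\rm(a)} If $\fa_\hbar$ is trivial and is constant modulo $\hbar^n$, then its
$\hbar^n$-term is a coboundary.

{\rm(b)} If $\dim\fa<\infty$ and $\fa_\hbar$ becomes trivial over $\bar\kk$, then
it is trivial.
\end{lemma}

\pf (a) Let $g:\fa\hh\to\fa_\hbar$ be an isomorphism. After composing with an
automorphism of $\fa$, we have $g=\id+\hbar^jy+\cdots$ with $j\geq1$. If $j<n$,
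then $y$ is a derivation of the Lie bialgebra $\fa$, and we replace $g$ by
$g\circ\exp(-\hbar^jy)$. We reach $j=n$, which gives the claim.

(b) The first nonconstant term is a coboundary over $\bar\kk$, hence over $\kk$.
Remove it by some $\id+\hbar^ny$ and repeat. \epf

\subsection{Associators}\label{sec:assoc}

Associators are group-like, and normalized so that the braiding is
$e^{\hbar t/2}$ followed by the flip. We use the following facts from
\cite[\S5]{Dr2}. Associators exist over $\mathbb Q$, have no linear term, and
form a torsor under the group $\on{GRT}_1(\kk)$. Its Lie algebra $\grt_1$ is
graded. The component $\grt_1^{(n)}$ consists of the Lie polynomials $\psi(A,B)$
of degree $n$ satisfying the linearized duality, hexagon and pentagon
equations, and it vanishes for $n\leq2$. The lowest term of a difference of two
associators lies in $\grt_1$. For $\psi\in\grt_1^{(n)}$, the formula
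$(\Phi\cdot g)(A,B)=\Phi(gAg^{-1},B)g$ for the action gives
\begin{equation}\label{Phipsi}
\Phi\cdot\exp(\psi)=\Phi+\psi+\text{terms of degree}\geq n+2 .
\end{equation}

\subsection{The Etingof--Kazhdan construction}

We follow \cite[\S\S7--9]{EK1} and \cite[\S1.4]{EK2}; see \cite[\S\S2,6]{ATL} for
the statements on modules. Let $\DY_\fa$ be the category of Drinfeld--Yetter
modules over $\fa$, with Casimir operator $t$. If $\dim\fa<\infty$, these are the
modules over the double $\fd=\fa\oplus\fa^*$. The braided category $\DY^\Phi_\fa$
has associativity constraint $\Phi=\Phi(\hbar t_{12},\hbar t_{23})$.

It contains a cocommutative coalgebra $M_-=U(\fa)$, whose coaction kills $1$ and
equals $-\delta$ on $\fa$, and a commutative topological algebra $M_+^*$. If
$\dim\fa<\infty$, then $M_-=U(\fd)/U(\fd)\fa^*$, and $M_+^*$ is dual to the
coalgebra $M_+=U(\fd)/U(\fd)\fa$. The functor
$\cF(V)=\on{Hom}(M_-,M_+^*\otimes V)\simeq V\hh$ has a tensor structure
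$J_{V,W}:\cF(V)\otimes\cF(W)\to\cF(V\otimes W)$, and $Q_\Phi(\fa)=\cF(M_-)$. We
need two properties of this construction.

\begin{itemize}
\item[(E1)] $J$ and the bialgebra structure of $\cF(M_-)$ are built only from the
braided structure, the algebra $M_+^*$ and the coalgebra $M_-$. The parameter
$\hbar$ enters only through $\Phi$ and the braiding, and its exponent is the
degree in the sense of \S\ref{sec:QF}.
\item[(E2)] $Q_\Phi(\fa)$ acts naturally on $\cF(V)$, and $J$ is a natural
isomorphism of $Q_\Phi(\fa)$-modules. Modulo $\hbar$, these are the action of
$U(\fa)$ and the identity. Both are given by universal formulas in the bracket,
cobracket, action and coaction. Hence they respect gradings, and they commute
with linear maps which intertwine actions and coactions along a morphism of Lie
bialgebras.
\end{itemize}

\subsection{The co-Hochschild complex}\label{sec:cartier}

For a coalgebra $C$ with a distinguished group-like element $1$, let $\partial$
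be the co-Hochschild differential of $C^{\otimes\bullet}$. In low degrees,
$$
\partial w=w\otimes1-\Delta w+1\otimes w,\qquad
\partial f=f^{2,3}-f^{12,3}+f^{1,23}-f^{1,2}.
$$
For $C=S(W)$, alternation identifies the cohomology with $\wedge^\bullet W$
\cite{Dr1}. This is a statement about Schur functors. So there is an operator
$h$, natural in $W$, such that $\partial h\chi=\chi$ for each cocycle $\chi$ with
$\on{Alt}\chi=0$.

We transport $h$ to $C=U(\fd)$ by symmetrization. It commutes with the adjoint
action. It preserves the PBW filtration, as well as the filtration induced by
any Lie algebra filtration of $\fd$. In particular, an invariant $2$-cocycle $f$
equals $\partial z$ with $z$ central, provided that $f$ is symmetric or that
$(\wedge^2\fd)^\fd=0$.

\section{Independence of the associator in finite dimension}

\begin{thm}\label{thm:fd}
If $\fa$ is a finite dimensional Lie bialgebra, then
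$Q_\Phi(\fa)\simeq Q_{\Phi'}(\fa)$ for all associators $\Phi,\Phi'$.
\end{thm}

The proof occupies this section. By (\ref{crit}) and Lemma \ref{lem:def}(b), we
may assume that $\kk$ is algebraically closed. We fix $\Phi$ and $\Phi'$. A {\em
metric Lie algebra} is a finite dimensional Lie algebra $\fd$ with a
nondegenerate invariant symmetric form; $t\in S^2\fd$ denotes the inverse form.

\subsection{Twists}

A {\em twist} for $\fd$ is a symmetric $\fd$-invariant element
$F\in U(\fd)^{\otimes2}\hh$ such that $F\equiv1$ modulo $\hbar$ and
\begin{equation}\label{twist}
\Phi\,F^{12,3}F^{1,2}=F^{1,23}F^{2,3}\,\Phi' .
\end{equation}
After multiplication by a scalar, a twist is counital. Parts (a) and (b) below
are due to Drinfeld \cite{Dr1,Dr2}. We repeat the argument in order to obtain
(c).

\begin{lemma}\label{lem:twist}
{\rm(a)} There is a twist $F\equiv1$ modulo $\hbar^2$.

{\rm(b)} Any other twist equals $F\,(z\otimes z)\Delta(z)^{-1}$ with
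$z\in1+\hbar U(\fd)\hh$ central.

{\rm(c)} Suppose that $\fd$ has a decreasing Lie algebra filtration
$(\fd_{(j)})_{j\geq0}$ with $t\in(\fd\otimes\fd)_{(2)}$. Call a series
$\sum\hbar^kx_k$ {\em tame} if each $x_k$ lies in the term of index $2k$ of the
induced filtration. Then $F$ in {\rm(a)} can be chosen tame.
\end{lemma}

\pf Let $F$ be symmetric and invariant, and solve (\ref{twist}) modulo
$\hbar^k$. We start with $F=1$ and $k=2$. Set
$\Phi''=(F^{1,23}F^{2,3})^{-1}\Phi F^{12,3}F^{1,2}$. As $F$ commutes with $t$,
the element $\Phi''$ satisfies the same duality, hexagon and pentagon equations
as $\Phi'$.

Let $\chi$ be the $\hbar^k$-term of $\Phi''-\Phi'$. It is invariant, and the
three equations give
$$
\chi^{3,2,1}=-\chi,\qquad \chi^{3,1,2}-\chi^{1,3,2}+\chi=0,\qquad\partial\chi=0 .
$$
The second one implies $\on{Alt}\chi=0$. Since
$\partial(f^{2,1})=-(\partial f)^{3,2,1}$ for all $f$, the symmetric part $f$ of
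$h\chi$ satisfies $\partial f=\chi$. So $F(1+\hbar^kf)$ solves (\ref{twist})
modulo $\hbar^{k+1}$. This proves (a). In the situation of (c), $\Phi$ and
$\Phi'$ are tame and each step preserves tameness.

The lowest term of the difference of two twists is a symmetric invariant
cocycle, hence the coboundary of a central element. Multiplication by
$(z\otimes z)\Delta(z)^{-1}$ takes twists to twists, so (b) follows by successive
approximation. \epf

\subsection{Lagrangian subalgebras}

Let $\fg=\fg^\perp$ be a Lagrangian subalgebra of $\fd$, and set
$M=U(\fd)/U(\fd)\fg$. This is a coalgebra in $\fd$-modules. It is isomorphic to
$S(\fd/\fg)$ as a coalgebra, and its primitive part is $\fd/\fg$. Since
$t\in\fg\otimes\fd+\fd\otimes\fg$, the operator $t$ kills $M^\fg\otimes M^\fg$.

Say that $(\fd,\fg)$ is {\em rigid} if there is $u\in1+\hbar M^\fg\hh$ such that
\begin{equation}\label{rigid}
\Delta u=F\cdot(u\otimes u).
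\end{equation}
This property does not depend on the twist $F$: in Lemma \ref{lem:twist}(b),
replace $u$ by $z^{-1}u$.

\begin{prop}\label{prop:rigid}
Every Lagrangian subalgebra of a metric Lie algebra is rigid.
\end{prop}

We first treat two special cases and a reduction step.

\begin{lemma}\label{lem:cases}
The pair $(\fd,\fg)$ is rigid in each of the following cases:

{\rm(a)} $\fg$ is semisimple;

{\rm(b)} $\fd$ has an isotropic ideal $\fii$ with
$[\fii^\perp,\fii^\perp]\subset\fii$.
\end{lemma}

\pf Take $F\equiv1$ modulo $\hbar^2$. Suppose that $u\in1+\hbar M^\fg\hh$ satisfies
$$F(u\otimes u)-\Delta u=\hbar^kc+\cdots,\qquad k\geq2;$$
we start with $u=1$. The element $c$ is symmetric and $\fg$-invariant. Modulo
$\hbar^{k+1}$,
\begin{align*}
(\Delta\otimes\id)\Delta u&=F^{12,3}F^{1,2}u^{\otimes3}-\hbar^k(c^{1,2}+c^{12,3}),\\
(\id\otimes\Delta)\Delta u&=F^{1,23}F^{2,3}u^{\otimes3}-\hbar^k(c^{2,3}+c^{1,23}).
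\end{align*}
The two left sides are equal. They are fixed by $\Phi$, because $\Phi$ commutes
with the action of $\fd$ and fixes $1^{\otimes3}$. Also, $\Phi'$ fixes
$u^{\otimes3}$. Applying $\Phi$ to the first line and using (\ref{twist}), we get
$\partial c=0$.

As $c$ is symmetric, $c=\partial w$ for some $w\in M$. For $x\in\fg$ we have
$\partial(xw)=xc=0$, so $xw\in\fd/\fg$. If $w$ can be chosen $\fg$-invariant, then
$u-\hbar^kw$ solves (\ref{rigid}) modulo $\hbar^{k+1}$, and we can continue.

In case (a), $x\mapsto xw$ is a $1$-cocycle of $\fg$ with values in $\fd/\fg$. By
Whitehead's lemma, we can make $w$ invariant by adding a primitive element.

In case (b), invariance of the form gives $[\fii^\perp,\fii]=0$. So
$$\fd_{(0)}=\fd,\quad \fd_{(1)}=\fii^\perp,\quad \fd_{(2)}=\fii,\quad \fd_{(3)}=0$$
is a Lie algebra filtration, and $t\in(\fd\otimes\fd)_{(2)}$. Choose $F$ tame,
give $M$ the quotient filtration, and assume inductively that $u$ is tame. Then
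$c\in(M\otimes M)_{(2k)}$.

Choose a basis of $\fd$ adapted both to $\fg$ and to the filtration. Each basis
vector has a weight $0$, $1$ or $2$. The ordered monomials in the basis vectors
outside $\fg$, applied to $1$, form a basis of $M$, and $M_{(j)}$ is spanned by
those of weight $\geq j$. In this basis $\Delta$ is the coproduct of a polynomial
ring, so $\partial$ preserves the weight. We can therefore take $w\in M_{(2k)}$.
Then $xw\in M_{(2k)}\cap(\fd/\fg)$, which is zero since $2k>2$. So $w$ is
invariant, and $u-\hbar^kw$ is again tame. \epf

\begin{lemma}\label{lem:parabolic}
Let $\fd=\fs\oplus\fd'$ be an orthogonal sum of ideals, with $\fs$ semisimple.
Let $\fq=\mathfrak l\oplus\fn$ be a parabolic subalgebra of $\fs$ with nilradical
$\fn$, and assume that $\fg\subset\fq\oplus\fd'$. Set $\fd_0=\mathfrak l\oplus\fd'$
and $\fg_0=\fg\cap\fd_0$. Then $\fg_0$ is Lagrangian in $\fd_0$. If
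$(\fd_0,\fg_0)$ is rigid, so is $(\fd,\fg)$.
\end{lemma}

\pf We have $\fg=\fg^\perp\supset(\fq\oplus\fd')^\perp=\fn$. Hence
$\fg=\fg_0\oplus\fn$, and $\fg_0$ is Lagrangian.

Grade $\fd=\fn_-\oplus\fd_0\oplus\fn$ by an element of $\fs$ defining $\fq$. On
the part of total degree $0$ of $U(\fd)^{\otimes k}=U(\fd^{\oplus k})$, consider the
Harish-Chandra projection onto $U(\fd_0)^{\otimes k}$ along the left ideal
generated by $\fn^{\oplus k}$. It is a $\fd_0$-equivariant algebra morphism. It
commutes with coproducts and permutations, and it takes $t$ to the inverse form
of $\fd_0$. It therefore takes a twist $F$ for $\fd$ to a twist $F_0$ for $\fd_0$.

Let $u$ be the image in $M\hh$ of a solution of (\ref{rigid}) for
$(\fd_0,\fg_0,F_0)$. It lies in $(U(\fd_0)\cdot1)\hh$, which is killed by $\fn$.
So $u$ is $\fg$-invariant, and $F(u\otimes u)=F_0(u\otimes u)=\Delta u$. \epf

\subsection{The structure of metric Lie algebras}

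The next lemma belongs to the known structure theory; compare \cite{KO}. The use
of parabolic subalgebras in the proof after it is modelled on the
classification of Lagrangian subalgebras in the reductive case \cite{De}.

\begin{lemma}\label{lem:KO}
A metric Lie algebra is an orthogonal sum of ideals $\fd=\fs\oplus\fd'$, where
$\fs$ is semisimple and $\fd'$ satisfies the hypothesis of Lemma
\ref{lem:cases}{\rm(b)}.
\end{lemma}

\pf Let $\fii$ be a maximal isotropic ideal of $\fd$, and set
$\fe=\fii^\perp/\fii$. By maximality, every $\fd$-stable subspace of $\fe$ is
nondegenerate, hence is a direct summand of the Lie algebra $\fe$. If the radical
of $\fe$ is nonzero, the last nonzero term of its derived series is thus an
abelian direct summand. It meets $[\fe,\fe]$ trivially, so it is the whole
radical. Hence $\fe$ is reductive.

Since $[\fii^\perp,\fii]=0$, the preimage of $[\fe,\fe]$ in $\fii^\perp$ is a
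central extension of $[\fe,\fe]$. It is also an ideal of $\fd$. So its derived
algebra $\fs$ is a semisimple ideal of $\fd$, isometric to $[\fe,\fe]$. Take
$\fd'=\fs^\perp$. Then $\fii\subset\fd'$, and $(\fii^\perp\cap\fd')/\fii$ is the
center of $\fe$. \epf

\noindent{\em Proof of Proposition \ref{prop:rigid}.} We use induction on
$\dim\fd$. Write $\fd=\fs\oplus\fd'$ as in Lemma \ref{lem:KO}, and let $\fp,\fp'$
be the projections of $\fg$ to $\fs,\fd'$. If $\fp$ lies in a proper parabolic
subalgebra of $\fs$, we conclude by Lemma \ref{lem:parabolic}. Assume that it
does not.

Then $\fp$ is semisimple. Indeed, the normalizer of a nonzero subalgebra of
$\fs$ consisting of nilpotent elements lies in a proper parabolic subalgebra
\cite[Ch.~VIII, \S10]{Bou}. Applied to $[\fp,\on{rad}\fp]$, this shows that
$\on{rad}\fp$ is central in $\fp$. Let $x\in\on{rad}\fp$. Both Jordan components
of $x$ centralize $\fp$. The nilpotent one vanishes by the same theorem. The
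semisimple one vanishes because $\fp$ lies in no proper Levi subalgebra.

Take orthogonals inside $\fs$ and $\fd'$ respectively. Then $\fg\cap\fs=\fp^\perp$
and $\fg\cap\fd'=\fp'^\perp$, so
$$
\fp/\fp^\perp\simeq\fg/(\fp^\perp\oplus\fp'^\perp)\simeq\fp'/\fp'^\perp .
$$
This Lie algebra is semisimple. The nilpotent ideal $\fp'\cap\fii^\perp$ of
$\fp'$ has zero image in it, so $\fp'\cap\fii^\perp\subset\fp'^\perp$. Taking
orthogonals gives $\fp'\subset\fp'^\perp+\fii$. Therefore
$\fp'=\fp'^\perp+(\fp'\cap\fii)=\fp'^\perp$.

It follows that $\fg=\fp\oplus\fp'$. Both $(\fs,\fp)$ and $(\fd',\fp')$ are rigid
by Lemma \ref{lem:cases}. Since associators are group-like, the product of
twists for $\fs$ and $\fd'$ is a twist for $\fd$. The tensor product of the two
solutions of (\ref{rigid}) is then a solution for $(\fd,\fg)$. \epf

\subsection{End of the proof of Theorem \ref{thm:fd}}

Let $F$ be a counital twist for the double $\fd$ of $\fa$. It makes the identity
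functor a braided equivalence $\DY_\fa^{\Phi'}\to\DY_\fa^\Phi$. This equivalence
takes the coalgebra $(M_-,\Delta)$ to $(M_-,F\Delta)$, and the algebra
$(M_+^*,m)$ to $(M_+^*,mF^{-1})$.

Let $u$ solve (\ref{rigid}) for $\fg=\fa^*$, and let $\tilde u$ be the module
automorphism of $M_-\hh$ with $\tilde u(1)=u$. Then
$\Delta\tilde u=(\tilde u\otimes\tilde u)F\Delta$, since both sides are module maps
and agree on $1$. So $(M_-,F\Delta)\simeq(M_-,\Delta)$.

The product $mF^{-1}$ is dual to the coproduct $\bar F\Delta$ of $M_+$, where
$\bar F=(S\otimes S)(F)^{-1}$ and $S$ is the antipode of $U(\fd)$. The map
$x\mapsto S^{\otimes k}(x)^{-1}$ is multiplicative and commutes with coproducts.
It takes $\Phi$ to $\bar\Phi$, because $\Phi$ is group-like and $S^{\otimes 3}$
fixes the $t_{ij}$. So $\bar F$ is a twist for the associators
$\bar\Phi,\bar\Phi'$. Proposition \ref{prop:rigid} for $\fg=\fa$ now gives
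$(M_+^*,mF^{-1})\simeq(M_+^*,m)$. The theorem follows from (E1). \epf

\section{Dependence on the associator in infinite dimension}

\begin{thm}\label{thm:sep}
Let $\Phi\neq\Phi'$ be associators. There is an $\mathbb N$-graded Lie bialgebra
$\fa$, with finite dimensional components and finitely presented as a Lie
algebra, such that $Q_\Phi(\fa)\not\simeq Q_{\Phi'}(\fa)$.
\end{thm}

In this section, $\psi\in\grt_1^{(n)}$ is the lowest term of $\Phi'-\Phi$, so
$n\geq3$. We set $N=3n$.

\subsection{Comparison of the two functors}

\begin{lemma}\label{lem:compare}
We have $Q_{\Phi'}=\Inn(\Xi)\circ S(\varphi)\circ Q_\Phi$, with $\Xi\equiv\id$
modulo degree $n$ and $\varphi$ of order $\geq n$. For fixed $\Phi$ and
$\Phi'=\Phi\cdot\exp(\psi)$, the $n$th term $X$ of $\varphi$ depends linearly on
$\psi$.
\end{lemma}

\pf By (E1), $Q_{\Phi'}(x)-Q_\Phi(x)$ has degree $\geq n$ for $x=m,\Delta$, and its
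term of degree $n$ is linear in $\psi$.

For $x=\Delta$, this term is the coefficient of $\varepsilon$ in the coproduct
obtained by running the construction over $\kk[\varepsilon]/(\varepsilon^2)$, with
associativity constraint $1+\varepsilon\psi(t_{12},t_{23})$ and the flip as
braiding. As $\psi\in\grt_1$, these data define a symmetric monoidal category.
There $\cF$ is a symmetric functor, so $\cF(M_-)$ is cocommutative. Hence the
difference has degree $\geq n+1$ for $x=\Delta-\Delta^{op}$. If
$\Phi'=\Phi\cdot\exp(\psi)$, its term of degree $n+1$ is linear in $\psi$, by
(\ref{Phipsi}) and because $2n>n+1$.

The lowest terms $m_0,\Delta_0,\delta_0$ of $Q_\Phi(m)$, $Q_\Phi(\Delta)$,
$Q_\Phi(\Delta-\Delta^{op})$ are the co-Poisson bialgebra structure of the
enveloping algebra. Together with the unit and counit, they generate $S(\LBA)$
topologically, and the degree counts the occurrences of $\delta_0$ (the
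Milnor--Moore theorem; see \cite{EE}). So the operations of degree $\geq k$ are
topologically spanned by composites of $Q_\Phi(m)$, $Q_\Phi(\Delta)$,
$Q_\Phi(\Delta-\Delta^{op})$, the unit and the counit, in which
$Q_\Phi(\Delta-\Delta^{op})$ occurs at least $k$ times.

It follows that $Q_{\Phi'}\circ Q_\Phi^{-1}$ has order $\geq n$. Its $n$th term is
the derivation whose values on $m_0,\Delta_0,\delta_0$ are the three terms found
above. Now apply Fact \ref{fact:EG}. \epf

\subsection{A submodule moved by the twist}

Let $\fs=\fsl_N$, with the trace form. As in the proof of Lemma \ref{lem:twist},
$\psi(t_{12},t_{23})$ is an invariant cocycle with zero alternation. Set
$f=h\psi(t_{12},t_{23})\in(U(\fs)^{\otimes2})^\fs$, so that
$\partial f=\psi(t_{12},t_{23})$.

\begin{lemma}\label{lem:move}
There are finite dimensional irreducible $\fs$-modules $V_1,V_2$ and an
irreducible submodule $R\subset V_1\otimes V_2$ such that $f(R)\not\subset R$.
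\end{lemma}

\pf Suppose not. Then $f$ is a scalar on each isotypic component of each
$V_1\otimes V_2$. These modules separate the elements of $U(\fs)^{\otimes2}$, so
$f$ is central in $(U(\fs)^{\otimes2})^\fs$.

We pass to symbols, viewed as polynomial functions on powers of $\fs$. The
Poisson bracket on $\fs$ is $\{p,q\}(x)=\tr(x[\nabla p,\nabla q])$. The element
$\psi(t_{12},t_{23})$ has PBW degree $\leq n+1$, and therefore so has $f$. Let
$P(x,y,z)$ and $T(x,z)$ be their symbols in degree $n+1$.

The function $P$ is $\psi(\tr xy,\tr yz)$, computed with Poisson brackets. For
Lie polynomials $a,b$ in $x,z$, we have $\{\tr ya,\tr yb\}=\tr y[a,b]$ modulo
terms of order $\geq2$ in $y$. So the part of $P$ linear in $y$ is
$\tr(y\psi(x,z))$. Taking the part linear in $y$ of
$$P=T(y,z)-T(x+y,z)+T(x,y+z)-T(x,y),$$
we obtain
\begin{equation}\label{symbol}
\psi(x,z)=(\nabla_2T-\nabla_1T)(x,z)+\nabla_1T(0,z)-\nabla_2T(x,0).
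\end{equation}
By invariance of $T$, the last two terms commute with $z$ and with $x$
respectively.

Since $f$ is central, $T$ Poisson commutes with all invariant polynomials on
$\fs\times\fs$. So the vector field $([x,\nabla_1T],[z,\nabla_2T])$ kills these
polynomials. The group $\on{SL}_N$ has no nontrivial characters, so they generate
the field of rational invariants. By Rosenlicht's theorem, the vector field is
tangent to the orbit at a generic point $(x,z)$. Thus there is $w\in\fs$ with
$[x,\nabla_1T-w]=[z,\nabla_2T-w]=0$.

By (\ref{symbol}), $\psi(x,z)$ then lies in the sum of the centralizers of $x$
and $z$. Generically, these centralizers are spanned by the powers of $x$ and of
$z$. Hence the matrices
$$
1,\ x,\dots,x^{N-1},\ z,\dots,z^{N-1},\ \psi(x,z)
$$
are linearly dependent for generic $x,z\in\fs$, and therefore for all $x,z$.

Take $x=\sum x_ie_{i,i+1}$ and $z=\sum z_ie_{i,i+1}$, where $i\in\mathbb Z/N$ and
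the $x_i,z_i$ are indeterminates. A word of length $k$ in $x,z$ is supported on
the $k$th cyclic diagonal, and $x^k,z^k$ are independent for $0<k<N$. So
$x^n,z^n,\psi(x,z)$ are dependent.

The $(0,n)$ entries of these three matrices are polynomials $p_1,p_2,p_3$ in the
$x_i,z_i$ with $0\leq i<n$. The $(n,2n)$ and $(2n,0)$ entries are the same
polynomials in two other disjoint sets of variables. The resulting $3\times3$
determinant vanishes identically, so $p_1,p_2,p_3$ are dependent over $\kk$.
Distinct words of length $n$ have distinct monomials as $(0,n)$ entries. Hence
$\psi=\alpha A^n+\beta B^n$ with $\alpha,\beta\in\kk$. This is impossible for a
nonzero Lie polynomial of degree $n\geq2$. \epf

\subsection{Construction of the Lie bialgebra}

Let $\fb=\gl_N$, with the standard $r$-matrix
$$r=r'\otimes r''=\tfrac12\sum_ie_{ii}\otimes e_{ii}+\sum_{i<j}e_{ij}\otimes e_{ji}$$
and the cobracket $\delta(x)=[x\otimes1+1\otimes x,r]$. A $\fb$-module is a
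Drinfeld--Yetter module with coaction $v\mapsto r'\otimes r''v$. The Casimir
operator is $t=r+r^{2,1}=t_\fs+\frac1Nc\otimes c$, where $c$ is the unit matrix and
$t_\fs$ is the inverse form of $\fs$.

Take $V_1,V_2,R$ as in Lemma \ref{lem:move}. The operator $t_\fs$ acts on $R$ by
a rational number $\tau$. Let $c$ act by $1$ on $V_1$ and by $-N\tau$ on $V_2$.
Then $t(R)=0$.

Set $V=V_1\oplus V_2$, and let $L(V)$ be the free Lie algebra on $V$. We make
$\fb\ltimes L(V)$ a Lie bialgebra; this is an instance of Majid's bosonization
\cite{Ma}. For $v\in V$, put
$$\delta(v)=r''v\otimes r'-r'\otimes r''v .$$
This is the sum of $[v\otimes1+1\otimes v,r]$ and of the $\fb$-equivariant
expression $t\cdot(v\otimes1)$. So $\delta$ respects the relations $[x,v]=xv$ for
$x\in\fb$, and it extends to a $1$-cocycle. The co-Jacobi expression is again a
$1$-cocycle. It vanishes on $\fb$ and on $V$ by the classical Yang--Baxter
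equation, hence everywhere. For $v,w\in V$, the cocycle identity gives
$$
\delta([v,w])=r''[v,w]\otimes r'-r'\otimes r''[v,w]+t(v\otimes w)-t(v\otimes w)^{2,1}.
$$
As $t(R)=0$, the image $[R]\subset[V_1,V_2]$ of $R$ under the bracket satisfies
$\delta([R])\subset\fb\wedge[R]$. So it generates an ideal which is also a
coideal. We define
$$
\fa=\fb\ltimes\fn,\qquad \fn=L(V)/([R]).
$$
This Lie bialgebra is graded by $\mathbb N^2$, with $\fb,V_1,V_2$ in degrees
$(0,0),(1,0),(0,1)$. The total degree gives an $\mathbb N$-grading as in Theorem
\ref{thm:sep}.

\subsection{Recovering the relations from the quantization}

Set $K=\kk[\hbar]/(\hbar^{n+1})$. In this subsection all quantum objects are
reduced modulo $\hbar^{n+1}$, and $W_K=W\otimes K$. Primes refer to $\Phi'$. The
Hopf algebra $A=Q_\Phi(\fa)$ is $\mathbb N^2$-graded, and its part of degree $0$
is $H=Q_\Phi(\fb)$.

Apply (E2) to $\fb$-modules. We get an algebra morphism from $H$ to the algebra
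$U=U(\fb)_K$ of endomorphisms of the forgetful functor. It is the identity modulo
$\hbar$, hence an isomorphism. The tensor structure is given by an element
$J\in U\otimes U$, equal to $1$ modulo $\hbar$, with
\begin{equation}\label{Jeq}
\Phi\,J^{12,3}J^{1,2}=J^{1,23}J^{2,3}.
\end{equation}
Thus $H$ is identified with $U$, with the coproduct $J^{-1}\Delta(\cdot)J$.

\begin{lemma}\label{lem:invariant}
Let $\beta:A\to A'$ be a graded Hopf algebra isomorphism, equal to the identity
modulo $\hbar$. Let $\beta_0\in\on{Aut}(U)$ be its part of degree $0$. Then there
are $K$-linear automorphisms $\sigma_i$ of $(V_i)_K$ such that
$$
\sigma_i(xv)=\beta_0(x)\sigma_i(v)\quad(x\in U),\qquad
(\sigma_1\otimes\sigma_2)(J^{-1}R_K)=J'^{-1}R_K .
$$
\end{lemma}

\pf Let $P=U(\fa)/U(\fa)\fb\simeq U(\fn)$. This is a graded Drinfeld--Yetter
quotient of $M_-$. In total degrees $0,1,2$, its components are $\kk$, $V$ and
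$V^{\otimes2}/\hat R$, where $\hat R=\{\rho-\rho^{2,1}\mid\rho\in R\}$. Let $I$ be
its part of positive degree. The inclusions $\kk\subset P$ and $V\subset I$
intertwine actions and coactions along $\fb\subset\fa$.

By (E2), the augmentation ideal $H^+$ kills $1\in\cF(P)$. The resulting map
$A/AH^+\to\cF(P)$ is bijective modulo $\hbar$ and its target is $K$-free, so it is
an isomorphism. Hence $\beta$ induces a graded $\beta$-linear isomorphism
$\sigma:\cF(P)\to\cF'(P)$. Let $\sigma_i$ be its restriction to $(V_i)_K$. By (E2),
$H$ acts on $V_K\subset\cF(I)$ through $U$, which gives the first identity.

Let $Z\subset I\otimes P$ be the $\fa$-submodule generated by the lowest component
$V\otimes1$. The coaction maps this component to $\fb\otimes(V\otimes1)$, so $Z$ is
a Drinfeld--Yetter submodule. Its part of degree $2$ is spanned by the elements
$v\cdot(w\otimes1)=vw\otimes1+w\otimes v$ with $v,w\in V$. Therefore
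$$
Z\cap(I\otimes I)=\hat R\quad\text{in degree }2 .
$$

The $A$-module $\cF(Z)$ is generated by its lowest component, since this holds
modulo $\hbar$. Transport it by $J_{I,P}^{-1}$. We obtain the $A$-submodule $Y$ of
$\cF(I)\otimes\cF(P)$ generated by the lowest component. By naturality, $J_{I,P}$
restricts to $J_{I,I}$, and by (E2) the latter acts on $V_K\otimes V_K$ as the
element $J$. So
$$
Y\cap(\cF(I)\otimes\cF(I))=J^{-1}\hat R_K\quad\text{in degree }2 .
$$

Since $\beta$ respects coproducts, $\sigma\otimes\sigma$ takes $Y$ to $Y'$. It
therefore takes $J^{-1}\hat R_K$ to $J'^{-1}\hat R_K$. Projecting to
$(V_1\otimes V_2)_K$ gives the second identity. \epf

\begin{lemma}\label{lem:noiso}
There is no isomorphism $\beta$ as in Lemma \ref{lem:invariant}.
\end{lemma}

\pf Suppose that $\beta$ exists. Since $H^1(\fs,U(\fb))=0$, we can write
$\beta_0=\on{Ad}(g)\circ\gamma$, where $g\in1+\hbar U$ and the automorphism $\gamma$
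is the identity on $\fs$. Set
$$
G=\Delta(g)^{-1}J'(g\otimes g)\,(\gamma\otimes\gamma)(J)^{-1}.
$$
The compatibility of $\beta_0$ with the coproducts reads
$$G\,(\gamma\otimes\gamma)(\Delta x)\,G^{-1}=\Delta(\gamma x),\qquad x\in U.$$
Taking $x\in\fs$ shows that $G$ is invariant. Taking $x=c$ shows that the central
element $\gamma(c)$ is primitive, hence a multiple of $c$. So $\gamma$ commutes
with $\Delta$. Moreover, $\gamma^{\otimes3}$ fixes $\Phi$, which lies in
$U(\fs)_K^{\otimes3}$ because $\log\Phi$ is a Lie series without linear term.

Thus $(\gamma\otimes\gamma)(J)$ satisfies (\ref{Jeq}), while
$\Delta(g)^{-1}J'(g\otimes g)$ satisfies (\ref{Jeq}) for $\Phi'$. As $G$ is
invariant, comparing the two equations gives
\begin{equation}\label{Geq}
\Phi'\,G^{12,3}G^{1,2}=G^{1,23}G^{2,3}\,\Phi .
\end{equation}

The operator $g^{-1}\sigma_i$ commutes with $\fs$, so it is a scalar. It follows
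that $\gamma(x)$ and $x$ act in the same way on $(V_i)_K$. So, up to a scalar, $G$
acts on $(V_1\otimes V_2)_K$ as $\Delta(g)^{-1}J'(\sigma_1\otimes\sigma_2)J^{-1}$. By
Lemma \ref{lem:invariant}, $G$ preserves $R_K$.

Write $G=1+\hbar^kG_k+\cdots$. If $k<n$, then (\ref{Geq}) gives $\partial G_k=0$.
Since $(\wedge^2\fb)^\fb=0$, we have $G_k=\partial z_k$ with $z_k$ central. Divide
$G$ by $(z\otimes z)\Delta(z)^{-1}$, where $z=1+\hbar^kz_k$. This factor acts on
$R_K$ by a scalar, and dividing by it preserves (\ref{Geq}).

We may therefore assume that $G=1+\hbar^nG_n$. Then $G_n$ preserves $R$, and
(\ref{Geq}) gives $\partial G_n=\psi(t_{12},t_{23})=\partial f$. Hence $f-G_n$ is
the coboundary of a central element, and acts on $R$ by a scalar. So
$f(R)\subset R$, contrary to the choice of $R$. \epf

\subsection{End of the proof of Theorem \ref{thm:sep}}

Let $\varphi$ and $X$ be as in Lemma \ref{lem:compare}. The deformation
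$\fa^\varphi$ is constant modulo $\hbar^n$. Denote its $\hbar^n$-term by $X(\fa)$.

\begin{prop}\label{prop:cob}
$X(\fa)$ is not a coboundary. In particular, the derivation $X$ is not inner.
\end{prop}

\pf Suppose that $X(\fa)$ is the coboundary of $y$. As $X(\fa)$ is homogeneous of
degree $(0,0)$, we may replace $y$ by its component of degree $(0,0)$. Then
$\id+\hbar^ny$ is a graded isomorphism between $\fa^\varphi$ and the constant
deformation, modulo $\hbar^{n+1}$. Apply $Q_\Phi$ and compose with the
isomorphism given by $\Xi$. We obtain an isomorphism $\beta$ excluded by Lemma
\ref{lem:noiso}. \epf

By Lemma \ref{lem:def}(a), $\fa^\varphi$ is not trivial. Theorem \ref{thm:sep} now
follows from (\ref{crit}). \epf

\begin{rem}
In Lemma \ref{lem:move}, $R$ can be chosen rational, because a non-scalar
operator on a multiplicity space moves some rational line. So countably many Lie
bialgebras $\fa$, all defined over $\mathbb Q$, suffice for all pairs
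$\Phi,\Phi'$. If $X$ gives a coboundary on a direct sum, it gives one on each
summand. Hence, for the direct sum $\fa_\infty$ of these examples, the QUE
algebras $Q_\Phi(\fa_\infty)$ are pairwise non-isomorphic.
\end{rem}

\section{Classification of quantization functors}

\begin{thm}\label{thm:class}
The map $\Phi\mapsto Q_\Phi$ is a bijection from associators over $\kk$ to
equivalence classes of quantization functors.
\end{thm}

Let $\on{Out}_n$ be the space of derivations of $\LBA$ which raise the degree by
$n$, modulo inner derivations. We use the following known result.

\begin{fact}\label{fact:MW}
For $n\geq1$, $\dim\on{Out}_n=\dim\grt_1^{(n)}$.
\end{fact}

Indeed, $\on{Out}_n$ is the part of loop order $n$ of $H^0$ of the deformation
complex of the Lie bialgebra properad. By \cite{MW1}, this complex is
quasi-isomorphic to the oriented graph complex $\mathsf{GC}_3^{or}$, up to one
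class of loop order $0$. By \cite{Wi1,Wi2}, the part of loop order $n$ of
$H^0(\mathsf{GC}_3^{or})$ is $\grt_1^{(n)}$.

\medskip
\noindent{\em Proof of Theorem \ref{thm:class}.} Injectivity follows from Theorem
\ref{thm:sep}.

For a fixed $\Phi$, Lemma \ref{lem:compare} applied to $\Phi\cdot\exp(\psi)$ gives
a linear map $\grt_1^{(n)}\to\on{Out}_n$, $\psi\mapsto[X_\psi]$. It is injective by
Proposition \ref{prop:cob}, hence bijective by Fact \ref{fact:MW}.

Let $Q$ be a quantization functor. We construct presentations
$$Q=\Inn(\Xi_n)\circ S(\varphi_n)\circ Q_{\Phi_n},\qquad
\varphi_n\text{ of order}\geq n .$$
For $n=1$, take any $\Phi_1$ and use Fact \ref{fact:EG}. Given the $n$th
presentation, write the $n$th term of $\varphi_n$ as $X_\psi+\on{ad}(\eta)$, with
$\psi\in\grt_1^{(n)}$ and $\eta\in\LBA(\mathbf{id},\mathbf{id})$ of degree $n$. Set
$\Phi_{n+1}=\Phi_n\cdot\exp(\psi)$, and write
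$Q_{\Phi_{n+1}}=\Inn(\Xi)\circ S(\varphi)\circ Q_{\Phi_n}$ as in Lemma
\ref{lem:compare}. Then
$$\varphi_{n+1}=\Inn(e^{-\eta})\circ\varphi_n\circ\varphi^{-1}$$
has order $\geq n+1$. Inner automorphisms form a normal subgroup, and
$S(\Inn(e^\eta))$ is inner. So we obtain the next presentation, with
$\Xi_{n+1}\equiv\Xi_n$ modulo degree $n$.

The sequences $\Phi_n$ and $\Xi_n$ converge, and $\varphi_n$ tends to the
identity. In the limit, $Q=\Inn(\Xi_\infty)\circ Q_{\Phi_\infty}$. \epf

\section{Applications}

We write $\mathfrak D(\fa)$ and $D(U)$ for the classical and quantum doubles.
Duals of QUE algebras are QUE duals, and duals of graded objects are graded
duals, as in \cite[\S4]{EG}. We use \cite[Thms.~2.1 and 3.1]{EG} in the following
form. The isomorphisms (\ref{EGthm}) hold for Lie bialgebras which are finite
dimensional, or $\pm\mathbb N$-graded of {\em finite type}, i.e., with finite
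dimensional components. In the finite dimensional and $\mathbb N$-graded cases,
$Q_\Phi(\mathfrak D(\fa))\simeq D(Q_\Phi(\fa))$.

\subsection{The finite dimensional case}

\begin{thm}\label{thm:main}
Let $\fa$ be a finite dimensional Lie bialgebra, and let $Q,Q'$ be any
quantization functors. Then $Q(\fa)\simeq Q'(\fa)$, and
$$
Q(\fa^\theta)\simeq Q'(\fa)^\theta\quad\text{for all }\theta\in D_4,\qquad
Q(\mathfrak D(\fa))\simeq D(Q'(\fa)).
$$
\end{thm}

\pf By Theorem \ref{thm:class}, we may assume that $Q$ and $Q'$ are
Etingof--Kazhdan functors. The first statement is then Theorem \ref{thm:fd}. It
allows us to change the associator freely on each side of the isomorphisms of
\cite{EG}. \epf

Using a rational associator, we also see that $Q(\fa)$ has a form over
$\kk_0\hh$ whenever $\fa$ is defined over a subfield $\kk_0\subset\kk$.

\subsection{The graded case}

\begin{thm}
Let $Q$ be a quantization functor, let $\Phi$ be its associator, and let
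$\theta\in D_4$. The following conditions are equivalent:

{\rm(a)} $Q(\fa^\theta)\simeq Q(\fa)^\theta$ for all $\pm\mathbb N$-graded Lie
bialgebras $\fa$ of finite type;

{\rm(b)} $\epsilon(\theta)=1$ or $\Phi=\bar\Phi$.
\end{thm}

\pf We may assume that $Q=Q_\Phi$. Then (b) implies (a) by (\ref{EGthm}).
Conversely, assume (a) and $\epsilon(\theta)=-1$. By (\ref{EGthm}) for $\bar\Phi$,
$$Q_\Phi(\fa^\theta)\simeq Q_\Phi(\fa)^\theta\simeq Q_{\bar\Phi}(\fa^\theta).$$
The operation $\fa\mapsto\fa^\theta$ permutes the $\pm\mathbb N$-graded Lie
bialgebras of finite type. So Theorem \ref{thm:sep} gives $\Phi=\bar\Phi$. \epf

For example, the Knizhnik--Zamolodchikov associator is not even, since
$\zeta(3)\neq0$. Its functor commutes with $op$, $cop$ and $*$ on each finite
dimensional Lie bialgebra, but each of the three fails on some graded Lie
bialgebra.

\begin{rem}
The isomorphisms of Theorem \ref{thm:main} depend on choices, and we do not
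claim that they are natural in $\fa$. The proof uses the structure theory of Lie
algebras over a field. It does not cover Lie superbialgebras, or nonconstant
families of Lie bialgebras over $\kk\hh$.
\end{rem}

\end{document}
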